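\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\Z}{\mathbf Z}
\newcommand*{\C}{\mathbf C}
\newcommand*{\X}{\mathcal X}
\newcommand*{\di}{\mathrm d}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{Legendrian invariance of the cluster structure of a braid variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The braid variety of a positive braid is an invariant of a Legendrian link,
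but its cluster structure is constructed from a braid word. Casals, Gorsky,
Gorsky and Simental conjectured that Legendrian isotopies preserve the
cluster structure too. We prove this by applying path matrices and Gaussian
elimination to arbitrary fronts. We also show that the chart of every
orientable decomposable Lagrangian filling of such a link is a cluster torus,
and that decomposable cobordisms give full subquivers.
\end{abstract}

\section{Introduction}

K\'alm\'an \cite{kalman} attached to a positive braid word a product of
elementary matrices, its path matrix, and found that the augmentations of the
Legendrian closure are the points where this matrix has an
$LU$--decomposition. The varieties cut out by conditions of this kind are now
called braid varieties. The braid variety $X(\beta)$ is a moduli space of
augmentations, or of sheaves, of a Legendrian link $\Lambda_\beta$ with marked
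points. It is also a cluster variety \cite{gsw,cgglss,glss}. The first fact
does not depend on how the link is drawn, while the clusters are made from
the word $\beta$. This led Casals, E.~Gorsky, M.~Gorsky and Simental
\cite[section 5]{cggs} to the following.

\begin{conjecture}\label{conj}
The isomorphism $X(\beta)\to X(\beta')$ induced by a Legendrian isotopy from
$\Lambda_\beta$ to $\Lambda_{\beta'}$, matching the marked points, is a
quasi-cluster isomorphism. In particular, the quasi-cluster type of
$X(\beta)$ is a Legendrian isotopy invariant.
\end{conjecture}

We prove this conjecture. Links are oriented, and cluster variables are
matched up to signs, which depend on conventions.

The cases known to me concern particular isotopies. Braid moves and cyclic
rotations are treated in \cite{gsw,cgglss,glss}, and further families of
Legendrian loops by Hughes \cite{hughes}. A general isotopy, however, passes
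through fronts that have nothing to do with positive braids. Nor is it enough
to know that the two varieties are isomorphic, because one variety can carry
inequivalent cluster structures \cite{zhou}.

The situation for exact Lagrangian fillings is similar. A filling gives an
open torus in $X(\beta)$, and fillings are expected to be classified by
clusters; see Casals and Gao \cite{cg}, who realize every cluster of a
positive braid closure by a filling. The torus is known to be a cluster torus
for the admissible fillings of Gao, Shen and Weng \cite{gsw} and for Demazure
weaves \cite{cgglss}, all of whose slices are positive braids, and for the
fillings constructed in \cite{cw,cg}. We prove it for all orientable
decomposable fillings, whatever their slices are. We say nothing about
fillings that are not decomposable.

The idea is to avoid writing down any quiver for the intermediate fronts.
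Gaussian elimination along a front, with generic pivots, singles out an open
torus of $X(\beta)$. A Reidemeister move changes at most one boundary divisor
of this torus. For purely algebraic reasons, a torus that differs from a
cluster torus in one divisor is a mutation of it.

After the preliminaries of section \ref{sec:prelim}, we set up path matrices
for fronts in section \ref{sec:path} and prove two algebraic lemmas in section
\ref{sec:alg}. The central step is Theorem \ref{thm:torus}, which says that
the generic ruling of any front gives a cluster torus. Section \ref{sec:form}
constructs a $2$--form that records the directions of the arrows. The main
results are Theorem \ref{thm:isotopy}, which is Conjecture \ref{conj},
Theorem \ref{thm:filling} on fillings, and Theorem \ref{thm:cob} on
cobordisms. The last section contains examples.

\section{Preliminaries}\label{sec:prelim}

Varieties are complex and reduced. We assume familiarity with fronts of
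Legendrian links in the standard contact $3$--space and with the definition
of a cluster algebra.

\subsection{Fronts}

A strand of an oriented front is \emph{even} if it points to the right and
\emph{odd} otherwise. A crossing is \emph{even} if its two strands have the
same parity and \emph{odd} otherwise. Strands are numbered from the bottom up.

Our fronts carry marked points. A marked point is either \emph{single} and
labeled by a variable $t$, or belongs to a \emph{tied pair} labeled $-t^{-1}$
and $t$. Each variable is used for one single point or one pair only. We
require that every component be connected, by a possibly empty chain of tied
pairs, to a component with a single point. Cusps, crossings and marked points
are \emph{events}, and they have distinct $x$--coordinates.

A generic Legendrian isotopy is a sequence of the following \emph{moves}: the
three Reidemeister moves, the passage of a marked point through a crossing or
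a cusp, and the \emph{commutation}, in which two events on disjoint sets of
strands change their order. A move takes place in a vertical strip containing
no other events.

A \emph{pinch} cuts two adjacent strands of opposite parity and rejoins them
as a right cusp followed by a left cusp. We put a new tied pair on the upper
strand, one point on each side of the cut. This preserves our requirement on
marked points. An \emph{orientable decomposable cobordism} from $\Lambda_-$ to
$\Lambda_+$ \cite{ehk} is given by a sequence of moves and pinches that turns
$\Lambda_+$ into the split union of $\Lambda_-$ and some standard unknots,
which are then capped by discs. (The caps can always be postponed to the end.)
If $\Lambda_-$ is empty, it is a \emph{filling}.

\subsection{Braid varieties}

We write $\xi_j$ for the variables of a seed, with the frozen ones inverted,
and $(b_{jk})$ for its exchange matrix. For mutable $k$, let
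$\hat y_k=\prod_j\xi_j^{b_{jk}}$. The exchange relation reads
\begin{equation}\label{eq:exchange}
\xi_k\xi_k^*=M_k(1+\hat y_k),
\end{equation}
where $M_k$ and $\hat y_k$ are Laurent monomials in the $\xi_j$, $j\ne k$. The
\emph{cluster torus} of the seed is the set where no $\xi_j$ vanishes.

Let $B_i(z)$ be the identity matrix with the block
$\left[\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right]$ in rows and
columns $i,i+1$. The \emph{path matrix} \cite{kalman} of a positive word
$\beta=\sigma_{i_1}\cdots\sigma_{i_r}$ on $m$ strands is
$B_\beta(z)=B_{i_1}(z_1)\cdots B_{i_r}(z_r)$. We always assume, as is
customary, that the Demazure product of $\beta$ is the longest permutation
$w_0$. The \emph{braid variety} is
\[X(\beta)=\{\,z\in\C^r\mid w_0B_\beta(z)\text{ is upper triangular}\,\}.\]
The path matrix of the half twist $\Delta$ takes each value $uw_0$, with $u$
upper unitriangular, exactly once. Thus $X(\Delta\beta_0)$ is the set where
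$B_{\beta_0}$ has an $LU$--decomposition.

Let $P_j=B_{i_1}(z_1)\cdots B_{i_j}(z_j)$ and $\theta_j=\di P_j\cdot P_j^{-1}$.
Mellit's $2$--form \cite{mellit} is
$\omega_\beta=\sum_j\tr(\theta_{j-1}\wedge\theta_j)$.

We use the following results of \cite{cgglss,glss}. The two constructions
agree by \cite{compare}. For the algebraic properties in (a), see also
\cite{gls,splice}; part (c) is in \cite[section 9]{cgglss}. (Those papers have
a $-1$ in $B_i(z)$, which amounts to changing the signs of some $z_j$.)

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(a)] $X(\beta)$ is smooth and irreducible, and its coordinate ring is a
factorial cluster algebra. Distinct mutable cluster variables are
non-associate primes. The units are the non-zero constant multiples of Laurent
monomials in the frozen variables.
\item[(b)] The set where each product $B_{i_j}(z_j)\cdots B_{i_r}(z_r)$ lies
in the Bruhat cell of the Demazure product of
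$\sigma_{i_j}\cdots\sigma_{i_r}$ is a cluster torus.
\item[(c)] There is a constant $\kappa\ne0$, independent of $\beta$, such that
in every seed $\omega_\beta=\kappa\sum_{j<k}b_{jk}\dlog\xi_j\wedge\dlog\xi_k$,
up to terms in which both variables are frozen.
\end{itemize}
\end{theorem}

We denote the mutable part of the quiver of the seed in (b) by $Q_\beta$. A
product $Y=X(\beta)\times(\C^*)^e$ is viewed as a cluster variety with $e$
more frozen variables.

\begin{definition}\label{def:quasi}
An isomorphism $\Phi\colon Y\to Y'$ is \emph{quasi-cluster} if there are seeds
of $Y$ and $Y'$, and a bijection of their mutable indices, such that
$\Phi^*\xi'_k$ is a unit times $\xi_k$ and $\Phi^*\hat y'_k=\hat y_k$ for all
mutable $k$.
\end{definition}

This is Fraser's notion \cite{fraser}, except that a unit may include a
constant factor. As the $\hat y_k$ are matched exactly, the constants can be
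removed by composing $\Phi$ with an automorphism that rescales each cluster
variable. In our case they are signs (Remark \ref{rem:signs}). The two seeds
have the same mutable quiver, and the property passes to all their mutations.

\section{Path matrices along a front}\label{sec:path}

A \emph{complex} on $n$ strands is a vector space with a basis
$e_1,\ldots,e_n$, graded by the parities of the strands, and an odd, strictly
upper triangular operator $\partial$ with $\partial^2=0$. By
\emph{unitriangular} we now mean upper unitriangular and parity preserving.

\begin{definition}\label{def:X}
Scan a front $f$ from left to right, starting with the zero complex. At a
cusp, let $p$ and $q$ denote the vectors of the upper and lower strand.
\begin{itemize}
\item At a left cusp, add a direct summand with $\partial p=q$.
\item At a crossing of strands $i$ and $i+1$, multiply the basis on the right
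by $B_i(z)$. That is, replace $(e_i,e_{i+1})$ by $(ze_i+e_{i+1},e_i)$. If the
crossing is even, $z\in\C$ is a parameter. If it is odd, then $z=0$ and we
require that $\partial$ stay triangular.
\item At a marked point, multiply the vector of its strand by the label if the
strand is even, and by the inverse of the label if it is odd.
\item At a right cusp, require that the coefficient of $q$ in $\partial p$ be
$-1$, and divide by the subcomplex $\langle p,\partial p\rangle$.
\end{itemize}
Let $\X(f)$ be the variety of those values of the parameters $z\in\C$ and the
variables $t\in\C^*$ for which all requirements are met.
\end{definition}

All complexes that occur are acyclic. These are the $A$--form Morse complex
sequences of Henry and Rutherford \cite{hr}, who identify them with the
$2$--graded augmentations of the link.

\subsection{Standard fronts}

Take $m$ copies of the standard unknot, each a small vertical translate of the
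previous one, with the upper strands even. Insert $\Delta\beta$ in the upper
strands. This is a front of $\Lambda_\beta$, the $(-1)$--closure of
$\Delta\beta$. For $\beta=\Delta\beta_0$ it is isotopic to the Legendrian
closure of $\beta_0$ studied in \cite{kalman}. We call the front
\emph{standard} if all marked points are on the upper strands just after
$\beta$, with at least one single point on each.

After the braid, the matrix of $\partial$ from the upper to the lower strands
is $B_\Delta B_\beta$. The odd crossings on the right require it to be upper
triangular, and the right cusps determine one single label on each strand.
Hence
\begin{equation}\label{eq:standard}
\X(f)=Y\times\C^{\binom m2},\qquad Y=X(\beta)\times(\C^*)^e .
\end{equation}
With one marked point on each strand, as in Conjecture \ref{conj}, we have
$Y=X(\beta)$.

\subsection{Moves}

\begin{lemma}\label{lem:push}
Suppose that at some point of the scan we change the basis by a unitriangular
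matrix depending regularly on the earlier parameters. Then there is an
invertible regular substitution of the later crossing parameters after which
the requirements are the same as before, and all later complexes differ from
the old ones by unitriangular changes of basis.
\end{lemma}

\begin{proof}
We push the matrix $u$ to the right. This is clear at left cusps and marked
points. At a crossing, $uB_i(z)=B_i(z+u_{i,i+1})u'$ with $u'$ unitriangular.
Each requirement concerns a coefficient of $\partial$ between adjacent
strands, and $u$ does not change those.

At a right cusp, let $q^*$ be the coordinate function of $q$ and let
$K=\ker q^*\cap\ker(q^*\partial)$. This subcomplex has a basis consisting of
the vectors $e_j\neq p,q$, with multiples of $p$ added to those above the
cusp. It is a complement both to $\langle p,\partial p\rangle$ and to
$\langle\tilde p,\partial\tilde p\rangle$, where $\tilde p$ is the new vector
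of the upper strand. So it identifies the two quotients, and it does so by a
unitriangular matrix.
\end{proof}

\begin{proposition}\label{pro:moves}
A move from $f$ to $f'$ induces an isomorphism
$\X(f)\times\C^a\cong\X(f')\times\C^{a'}$. A pinch from $f$ to $f'$ induces an
isomorphism of $\X(f')$ with the open subset of $\X(f)$ where the coefficient
of $\partial$ between the two pinched strands is non-zero. In both cases, the
complexes outside the strip agree up to unitriangular changes of basis.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:push}, it suffices to match the parameters inside the strip
so that the outgoing complexes agree up to a unitriangular change.

A commutation changes neither the requirements nor the outgoing complex. The
same holds when a marked point passes a cusp and, after rescaling $z$, when it
passes a crossing.

For the third Reidemeister move, use the identity
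\[B_i(a)B_{i+1}(b)B_i(c)=B_{i+1}(c)B_i(b+ac)B_{i+1}(a)\]
of \cite{kalman}, which respects the vanishing of the parameters at odd
crossings. Since no two strands cross twice, every flag in the strip is
spanned by the vectors of the last basis, taken in the order of their strands.
Therefore on either side the requirements just say that the last matrix of
$\partial$ is triangular.

In the first move, let $s$ be the vector of the incoming strand. If it is
below the new cusp, $(s,q,p)$ becomes $(q+zs,s,p)$. The right cusp forces
$z=1$, and $q+s$ equals $s$ in the quotient. If it is above, $(q,p,s)$ becomes
$(q,s+zp,p)$. Now $z=-1$, and $p$ equals $s$ in the quotient. Either way the
complex is unchanged.

In the second move, a strand $s$ crosses both strands $p,q$ of a cusp. Exactly
one of the two crossings is even. If it comes first, then the requirement at
the odd crossing determines $z$ (at a left cusp, $z=0$), and the outgoing
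complex is the same as without the crossings. If it comes second, then the
requirement at the odd crossing is automatic, at a right cusp because
$\partial^2=0$. Thus $z$ is free, and it replaces $p$ by $p+zs$ or $s$ by
$s+zq$. At a right cusp this changes the quotient unitriangularly, by the
proof of Lemma \ref{lem:push}. At a left cusp, let $h$ send $q$ to $s$,
respectively $s$ to $p$, and the other basis vectors to zero. The chain
automorphism $1+z(\partial h+h\partial)$ performs the same replacement, and
its effect on the other vectors is unitriangular in the outgoing order.

For a pinch, let $\alpha$ be the coefficient in question. The right cusp
forces the first new marked point to multiply $p$ by $-1/\alpha$. This
determines $t$, and the second point then multiplies by $\alpha$. The outgoing
complex is the incoming one, written as $K\oplus\langle p,\partial p\rangle$.
\end{proof}

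\begin{remark}
These are the usual maps, and we take them as the definition of the map
induced by an isotopy or a decomposable cobordism. In the language of
\cite{cggs}, a point of $\X(f)$ gives the sheaf whose stalk at a point of the
plane is spanned by the strands below it \cite[section 7]{nrssz}.
Unitriangular changes become isomorphisms of sheaves, and the rules above
become the equivalences for Reidemeister moves in \cite[section 4]{stz}. If the
isotopy respects $\Z$--valued Maslov potentials, one may set the parameters of
non-zero degree to $0$ throughout, since all our formulas are homogeneous. A
standard front has no such parameters.
\end{remark}

\section{Algebraic results}\label{sec:alg}

In this section $Y=X(\beta)\times(\C^*)^e$. Of Theorem \ref{thm:known} we only
use part (a). The first lemma is a form of the cancellation theorem of Iitaka
and Fujita \cite{if}.

\begin{lemma}\label{lem:rigid}
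If $Z$ is irreducible, then a dominant morphism $\pi\colon Z\times\C\to Y$
does not depend on the coordinate $\tau$ of $\C$.
\end{lemma}

\begin{proof}
The volume form $\Omega=\bigwedge_j\dlog\xi_j$ only changes sign under
mutation. A cluster torus and its neighbors cover $Y$ up to codimension two,
so $\Omega$ is regular on $Y$. Evaluate $\pi^*\Omega$ on
$\partial/\partial\tau$ and on any $\dim Y-1$ rational vector fields of $Z$.
The result is a polynomial in $\tau$ over $\C(Z)$. It is also a determinant of
logarithmic derivatives of the non-zero polynomials
$\pi^*\xi_j\in\C(Z)[\tau]$. The entries in the column of
$\partial/\partial\tau$ have degree at most $-1$ in $\tau$, and the others have
degree at most $0$. So the result is zero. As $\di\pi$ is generically onto, it
must annihilate $\partial/\partial\tau$.
\end{proof}

Let us call an open subset of $Y\times\C^b$ a \emph{cell} if it is isomorphic
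to $(\C^*)^s\times\C^u$ for some $s$ and $u$. It is a \emph{cluster cell} if it
equals $T\times\C^b$ for a cluster torus $T$.

\begin{lemma}\label{lem:one}
Let $S$ be a cluster cell and $S'$ a cell. Suppose that both lie in an open
set $V$ such that $V\setminus S$ and $V\setminus S'$ are non-empty and
irreducible. Then $S'$ is a cluster cell, whose seed is that of $S$ or differs
from it by one mutation.
\end{lemma}

\begin{proof}
Exactly one variable $\xi_k$ of the seed of $S$ has zeros on $V$. The primes
without zeros on $V$ are therefore the other mutable $\xi_j$. Since $S'$ is
affine, its complement in $Y\times\C^b$ is a union of prime divisors. These
are the $\{\xi_j=0\}$ just mentioned and one more, say $\{\eta=0\}$, which
meets $V$.

Let $R$ be the ring of Laurent polynomials in all $\xi_j$, $j\ne k$, including
the frozen ones. By factoriality, these variables and $\eta$ form a basis of
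the units on $S'$ modulo constants. Hence the functions on the torus factor of
$S'$ form the Laurent polynomial ring $R[\eta^{\pm1}]$. By Lemma
\ref{lem:rigid}, applied to the projection $S'\to Y$, this ring contains
$\xi_k$ and $\xi_k^*$. Their product lies in $R$ by \eqref{eq:exchange}, so
\[\xi_k=c\,\eta^{l},\qquad\xi_k^*=c^*\eta^{-l}\]
with $c,c^*\in R$. Here $l\ne0$ because $\xi_k\notin R$. Thus $\eta$ divides
$\xi_k$ or $\xi^*_k$. Both are prime, so $\eta$ is a unit times one of them.
\end{proof}

\section{Rulings}\label{sec:rul}

Gaussian elimination brings an acyclic complex to Barannikov's normal form
\cite{bar}. That is, a unitriangular change produces a \emph{normal basis},
whose vectors come in pairs with $\partial a_j=\lambda a_i$, where $i<j$ and
$\lambda\ne0$. The pairing and the \emph{pivots} $\lambda$ are unique. Among
complexes with a fixed pairing, the pivots are regular functions and a normal
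basis can be chosen regularly.

\begin{definition}
A ($2$--graded normal) \emph{ruling} of $f$ pairs off the strands between any
two consecutive events, even with odd, as follows. The two strands of a cusp
are paired and the two strands of a crossing are not. Strands keep their
partners, except at certain even crossings, the \emph{switches}, where the two
strands exchange partners. At a switch the two pairs must be nested or
disjoint, as opposed to interlaced. Following a pair from its left cusp to its
right cusp, turning at the switches, we obtain an \emph{eye}.
\end{definition}

The next statement is due to Henry and Rutherford \cite{hr}. We include the
proof because we allow tied pairs, and because we need the behavior of the
pivots.

\begin{proposition}\label{pro:strata}
The pairings at any point of $\X(f)$ form a ruling. For every ruling $\rho$,
the stratum $\X_\rho$ of points with that ruling is isomorphic to
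$(\C^*)^s\times\C^u$ for some $s,u\ge0$.
\end{proposition}

\begin{proof}
The requirement at an odd crossing says that its strands are not paired. At a
right cusp it says that they are paired, with pivot $-1$.

At an even crossing, let $a$ be a normal basis on the left. Up to a
unitriangular change, the basis on the right is $aB_i(c)$, where $c-z$ is a
regular function of the earlier parameters. Let $v,w$ be two vectors of $a$ of
the same parity. The substitution $v\mapsto v+cw$ keeps the basis normal if
$v$ is the upper member of its pair and $w$ is a lower member. If both are
upper or both are lower, and the partner of $w$ is below the partner of $v$,
then it does so after a unitriangular correction of the partner of $v$. These
conditions hold for $(v,w)=(a_{i+1},a_i)$ if the two pairs are interlaced, and
for $(v,w)=(a_i,a_{i+1})$ otherwise.

So if the pairs are interlaced, or if $c=0$, the strands keep their partners
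and pivots. In the remaining case, the $LU$--decomposition
\[\begin{bmatrix}c&1\\1&0\end{bmatrix}=
\begin{bmatrix}1&0\\1/c&1\end{bmatrix}
\begin{bmatrix}c&0\\0&-1/c\end{bmatrix}
\begin{bmatrix}1&1/c\\0&1\end{bmatrix}\]
shows that the crossing is a switch, and that the pivots change as if $a_i$
and $a_{i+1}$ were multiplied by $c$ and $-1/c$.

Thus $\X_\rho$ has a free coordinate for each even crossing entered by
interlaced pairs, and an invertible one for each switch and each variable $t$.
There is one equation for each eye: its last pivot is $-1$. Invert this
equation if the upper strand of the eye is odd. Then multiplying an even
vector by $c$ contributes the factor $c$ to its eye, and multiplying an odd
vector contributes $c^{-1}$. Consider the graph whose vertices are the eyes
and whose edges are the switches and tied pairs. The variable of an edge
appears with exponents $1$ and $-1$ at its two ends, and a single label
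appears at one vertex. By our requirement on marked points, each component of
the graph has a single label. Choose a spanning tree rooted there. Working
from the leaves, we solve each equation for one variable, and what remains is
a torus.
\end{proof}

\begin{lemma}\label{lem:two}
Let $f$ and $f'$ differ by a move, and fix the pairings outside its strip.
These extend to the same number of rulings of $f$ as of $f'$, and this number
is at most two.
\end{lemma}

\begin{proof}
The equality is the local bijection by which the number of rulings is proved
to be invariant \cite{chp,fuchs}. If the strip has at most one even crossing,
every pairing in it is determined from the left or from the right. If two even
crossings are commuted, there are at most two choices for the pairing between
them. The remaining case is a third Reidemeister move on three strands of the
same parity. Their partners are not among them, so $S_3$ acts freely on the
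pairings in question. The crossings that are not switches therefore form a
subword of $\sigma_1\sigma_2\sigma_1$ (or $\sigma_2\sigma_1\sigma_2$) with a
prescribed image in $S_3$. No permutation has more than two such subwords.
\end{proof}

Let $f_0$ be a standard front, with $Y$ as in \eqref{eq:standard}. If $f$ is
obtained from $f_0$ by moves and pinches, then Proposition \ref{pro:moves}
provides an open embedding
\begin{equation}\label{eq:embed}
\X(f)\times\C^a\hookrightarrow Y\times\C^b .
\end{equation}
If $\X(f)$ is non-empty, it is thus irreducible. The strata are locally closed,
so exactly one of them is open. We call its ruling \emph{generic}, and we write
$S(f)$ for the image of this stratum times $\C^a$. It is a cell.

\begin{theorem}\label{thm:torus}
If $\X(f)$ is non-empty, then $S(f)$ is a cluster cell. Each move changes its
seed by at most one mutation, and pinches do not change it.
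\end{theorem}

\begin{proof}
On $f_0$, the pairings to the left and to the right of $\beta$ are constant.
After the $j$th letter of $\beta$, the matrix of $\partial$ is an upper
triangular matrix times the inverse of
$B_{i_{j+1}}(z_{j+1})\cdots B_{i_r}(z_r)$, and the pairing records its Bruhat
cell. So $S(f_0)$ is a cluster cell by Theorem \ref{thm:known}(b).

We proceed by induction, increasing $a$ and $b$ when necessary. All
intermediate varieties are non-empty because the last one is. A pinch passes
to an open subset, namely the union of the strata in which the two pinched
strands are paired. This subset contains the open stratum, which therefore
stays the same.

For a move from $f$ to $f'$, the two embeddings \eqref{eq:embed} have the same
image, and they define the same pairings outside the strip. Let $V$ be the
open set where those pairings are generic. It contains $S(f)$ and $S(f')$. By
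Lemma \ref{lem:two} and Proposition \ref{pro:strata}, either
$V=S(f)=S(f')$, or else each of $V\setminus S(f)$ and $V\setminus S(f')$ comes
from a single stratum and so is non-empty and irreducible. In the latter case
we apply Lemma \ref{lem:one}.
\end{proof}

\section{A two-form}\label{sec:form}

Cluster tori do not change when all arrows in a component of the quiver are
reversed. To rule out such reversals, we extend Mellit's form to the open
stratum of any front.

Let $e^0,\ldots,e^r$ be homogeneous bases of one graded vector space,
depending on parameters. Write them as matrices in a reference basis, put
$\theta_j=\di e^j\cdot(e^j)^{-1}$ and $\theta_{r+1}=\theta_0$, and let
\[\langle e^0,\ldots,e^r\rangle=\sum_{j=0}^r\str(\theta_j\wedge\theta_{j+1}),\]
where $\str$ is the even trace minus the odd trace. The pairing
$\str(\theta\wedge\theta')$ is skew-symmetric, so this behaves like the area of
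a polygon. It is additive when the polygon is cut along a diagonal, and it
depends only on the differences $\theta_i-\theta_j$. It is therefore
independent of the reference basis. Reordering a basis has no effect.

A \emph{reduced basis} of a complex is obtained from a normal one by
multiplying the lower member of each pair by the pivot. On a stratum,
$\partial$ is constant in a reduced basis. We use two rules.
\begin{itemize}
\item[(A)] If the bases, suitably ordered, span the same flag, then only the
diagonals of the transition matrices matter. In particular, such a triangle
has zero form if two of its vertices differ unitriangularly.
\item[(B)] If all the bases are reduced (possibly for different flags), then
the form is zero. Indeed, the $\theta_i-\theta_j$ take values in chain maps,
and a chain map of an acyclic complex has supertrace zero.
\end{itemize}

At a crossing or a marked point, let $e^-,e^+$ be the bases before and after
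the event, and let $s^-,s^+$ be corresponding reduced bases. The \emph{term} of
the event is $\langle s^-,e^-,e^+,s^+\rangle$. Let $\omega_f$ be the sum of all
terms.

\begin{lemma}\label{lem:term}
A term depends neither on the choice of $s^\pm$ nor on the changes of basis in
Lemma \ref{lem:push}. It vanishes at a crossing that is not a switch. At a
switch or a marked point, it is a fixed expression in the pivots, before and
after the event, of the eyes that pass through it.
\end{lemma}

\begin{proof}
Two choices of $s^-$ differ unitriangularly. Changing the choice adds two
triangles, one of which vanishes by (A) and the other by (B). The same goes for
$s^+$. At a marked point, (A) shows that unitriangular changes of $e^\pm$ do not
matter. At a crossing, $e^+$ is a reordered unitriangular transform of $e^-$,
so the term equals $\langle s^-,e^+,s^+\rangle$. Lemma \ref{lem:push} changes
$e^+$ by a matrix that is unitriangular for both flags. This adds two
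triangles that vanish by (A).

If the crossing is not a switch, the proof of Proposition \ref{pro:strata}
gives a basis that is normal on both sides. So we may take $s^-=s^+$, up to
order, and the term is zero. For the last claim, take $e^-$ normal. The other
eyes split off and contribute nothing. What remains depends on the incoming
pivots and on $c$ or $t$, which can be read off from the outgoing pivots.
\end{proof}

\begin{proposition}\label{pro:form}
Moves and pinches preserve $\omega_f$, viewed as a rational form on
$Y\times\C^b$. For a standard front, $\omega_f-\omega_\beta$ is a linear
combination of forms $\dlog v\wedge\dlog v'$, where $v,v'$ are units on $Y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:term}, the terms outside the strip do not change, and neither
does the term of an event that is commuted with a cusp. The second Reidemeister
move creates no switch. The first creates one switch, at which the small eye
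has constant pivots and the pivot of the other eye changes at most by a sign.
Its term is a $2$--form in one variable, hence zero. For the same reason a
marked point next to a cusp has zero term. This covers the passage of a marked
point through a cusp, and also the pinch.

In a strip without cusps, with successive bases $e^0,\ldots,e^r$, additivity
and (B) show that the terms add up to
\begin{equation}\label{eq:strip}
\langle s^0,e^0,\ldots,e^r,s^r\rangle
=\langle s^0,e^0,e^r,s^r\rangle+\langle e^0,\ldots,e^r\rangle .
\end{equation}
In each remaining move, $e^0$ and $e^r$ are the same for both fronts. The last
summand is zero by (A): all $e^j$ can be ordered to span the first flag, and
each diagonal entry changes at most once.

For a standard front, apply \eqref{eq:strip} to the strip containing
$\Delta\beta$ and the marked points; all other crossings are odd. Cut off the
polygon formed by the bases along $\beta$. Its form is $\omega_\beta$. The
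vertices of the remaining polygon can be ordered to span the first flag, and
the diagonal entries of their transition matrices are units on $Y$. Now use
(A).
\end{proof}

\section{Isotopies and fillings}\label{sec:main}

Consider a Legendrian isotopy of oriented links from a standard front $f$ of
$\Lambda_\beta$ to a standard front $f'$ of $\Lambda_{\beta'}$, which matches
the marked points. The braids may have different numbers of strands. Let $Y$
and $Y'$ be as in \eqref{eq:standard}. The isotopy induces an isomorphism
$Y\times\C^b\cong Y'\times\C^{b'}$. By Lemma \ref{lem:rigid}, this map and its
inverse descend, giving the \emph{induced isomorphism} $\Phi\colon Y\to Y'$.

\begin{theorem}\label{thm:isotopy}
The isomorphism $\Phi$ is quasi-cluster. In particular, Conjecture \ref{conj}
holds, and every Legendrian loop of $\Lambda_\beta$ acts on $X(\beta)$ by a
quasi-cluster automorphism.
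\end{theorem}

\begin{proof}
The cell $S(f')$ lies over the cluster torus $T'\subset Y'$ of Theorem
\ref{thm:known}(b). By Theorem \ref{thm:torus}, it also lies over a cluster
torus $T\subset Y$. Thus $\Phi(T)=T'$. Comparing the prime divisors of the
complements, we can number the mutable variables so that $\Phi^*\xi'_k$ is a
unit times $\xi_k$.

By Proposition \ref{pro:form}, $\Phi^*\omega_{f'}=\omega_f$. By the same
proposition and Theorem \ref{thm:known}(c), for each mutable $k$ we have
\[\omega_f=\kappa\dlog\hat y_k\wedge\dlog\xi_k
+\text{terms that do not involve }\xi_k,\]
and similarly for $\omega_{f'}$. Units do not involve $\xi_k$, so
$\dlog\Phi^*\hat y'_k=\dlog\hat y_k$. Hence the ratio of $\Phi^*\hat y'_k$ and
$\hat y_k$ is constant. By \eqref{eq:exchange}, both are equal to $-1$ at a
general point of $\{\xi_k=0\}$.
\end{proof}

\begin{corollary}
If $\Lambda_\beta$ and $\Lambda_{\beta'}$ are Legendrian isotopic as oriented
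links, then $Q_\beta$ and $Q_{\beta'}$ are mutation equivalent.
\end{corollary}

\begin{proof}
Add single points to the two standard fronts until corresponding components
have equally many. This only adds frozen variables. At the end of the isotopy,
slide the points into place.
\end{proof}

\begin{remark}\label{rem:signs}
The constants allowed in Definition \ref{def:quasi} are $\pm1$ for $\Phi$.
Indeed, all formulas of section \ref{sec:path} are integral, so $\Phi$ is an
isomorphism over $\Z$. The product of $X(\beta)$ and the unitriangular group is
isomorphic over $\Z$ to the open set of all $z$ for which $B_\beta(z)$ is in
the big Bruhat cell. Hence each prime number defines a valuation of
$\mathbf Q(Y)$, and $\Phi$ respects these valuations. Up to sign, the variables
of the initial seed form a basis of the Laurent monomials in the pivots and
labels \cite{glss,compare}, so they stay algebraically independent modulo every
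prime. By \eqref{eq:exchange}, the same holds in each seed. Thus the constants
are rational numbers all of whose valuations vanish.
\end{remark}

Next let $L$ be an orientable decomposable filling of $\Lambda_\beta$, where we
use one single point on each strand. Its last front $f$ is a union of standard
unknots without crossings. It has only one ruling, so $T_L=\X(f)$ is a torus by
the proof of Proposition \ref{pro:strata}. This is the torus of decorated rank
one local systems on $L$. By Lemma \ref{lem:rigid}, the embedding
\eqref{eq:embed} descends to a map $T_L\to X(\beta)$, the \emph{chart} of $L$.

\begin{theorem}\label{thm:filling}
The chart of any orientable decomposable filling of $\Lambda_\beta$ is an
isomorphism onto a cluster torus of $X(\beta)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:torus}, \eqref{eq:embed} is an isomorphism from
$T_L\times\C^a$ to $T\times\C^b$ for a cluster torus $T$. Restrict it to the
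subrings spanned by the units.
\end{proof}

The following was proved in \cite{gsw} for admissible cobordisms between
positive braid closures.

\begin{theorem}\label{thm:cob}
If there is an orientable decomposable cobordism from $\Lambda_{\beta'}$ to
$\Lambda_\beta$, then $Q_{\beta'}$ is a full subquiver of a quiver that is
mutation equivalent to $Q_\beta$.
\end{theorem}

\begin{proof}
We may choose additional single points on the last front $f$ and carry them
back to the first one. After sliding marked points at both ends, the first
front is standard, and $f$ consists of a standard front of $\Lambda_{\beta'}$
and of unknots with at least one single point each. Each unknot determines one
label, and its terms involve labels only. So \eqref{eq:standard} and the second
claim of Proposition \ref{pro:form} hold for $f$.

Thus \eqref{eq:embed} identifies some $Y'\times\C^{b'}$ with an open set
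$W\subset Y\times\C^b$. By Theorem \ref{thm:torus}, $S(f)$ is a cluster cell
for both $Y$ and $Y'$. Up to units on $W$, the mutable $\xi'_k$ are then
exactly those $\xi_k$ that have zeros on $W$. For two such indices, the
coefficient of $\dlog\xi_j\wedge\dlog\xi_k$ in $\omega_f$ is not affected by
these units. By Proposition \ref{pro:form} it equals both $\kappa b_{jk}$ and
$\kappa b'_{jk}$.
\end{proof}

\section{Examples}

\begin{example}
Even a commutation can be a mutation. Take two nested standard unknots, and
insert a crossing with parameter $z$ in the two upper strands and one with
parameter $z'$ in the two lower strands. Put a single point just before each
right cusp. This is a Hopf link. After both crossings, the coefficient of
$\partial$ between the two middle strands is $1-zz'$, and
$\X(f)=\{\,1-zz'\ne0\,\}$. The open stratum is $\{z\ne0\}$ if the upper
crossing comes first, and $\{z'\ne0\}$ otherwise. These are the two cluster
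tori of type $A_1$.
\end{example}

\begin{example}
Reversing the orientation of every component exchanges even and odd strands.
This leaves $\X(f)$ unchanged, up to inverting the labels, and negates
$\omega_f$. So an isotopy from $\Lambda_\beta$ to the reverse of
$\Lambda_{\beta'}$ still carries cluster tori to cluster tori, but it relates
$Q_\beta$ to the opposite of $Q_{\beta'}$. This is why our links are oriented.
\end{example}

\begin{example}
The Legendrian closure of $\sigma_1^n$ has a quiver of type $A_{n-1}$, and that
of $(\sigma_1\sigma_2)^3$ has one of type $D_4$. Every component of a full
subquiver of a quiver of mutation type $A$ again has mutation type $A$. By
Theorem \ref{thm:cob}, there is no orientable decomposable cobordism from the
$(3,3)$ torus link to the $(n,2)$ torus link, however large $n$ is.
\end{example}

\end{document}
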